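\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Glie}{\mathfrak{g}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Lo}{\mathcal{L}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\End}{End}
\newcommand{\demo}{\noindent{\it Proof:}\quad}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\title{Primitive Ideals of Quantum Loop Algebras and Drinfel'd Coproduct}
\author{Claude}
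\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the primitive ideals of the quantum loop algebra of any simple Lie algebra, and of all its shifted versions, when $q$ is not a root of unity. The zero ideal is primitive. The others are parametrized, up to explicit signs, by the simple finite dimensional modules $M$ of shifted quantum loop algebras. The shift gives the Gelfand-Kirillov dimension of the quotient, and the Goldie rank is $\dim M$. The main tool is the deformed Drinfel'd coproduct with one factor represented in a quantum torus. We show that a gauge transformation removes its infinite sums, and that the resulting morphism describes an Ore localization.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

We fix a complex simple Lie algebra $\Glie$ and a number $q\in\CC^*$ of infinite multiplicative order.

The simple modules of an enveloping algebra can rarely be classified, and the basic problem is to classify their annihilators, the primitive ideals. For $U(\Glie)$ this theory was built on the theorem of Duflo \cite{Du}, and for $\U_q(\Glie)$ it is the subject of Joseph's book \cite{Jo}. Premet, Losev and Brundan \cite{Pr,Lo,Br} related the primitive ideals of $U(\Glie)$ and their Goldie ranks to finite dimensional modules of other algebras, the finite $W$-algebras.

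Much less is known in affine type. Chari \cite{Ch} determined the annihilators of Verma modules. Biswal and Sierra \cite{BS} proved that proper quotients of the enveloping algebra of a loop algebra have polynomial growth. For the quantum loop algebra $\U_q(L\Glie)$, the primitive ideals of finite codimension are given by the theorem of Chari and Pressley \cite{CP}. Other quotients are the truncations of Finkelberg and Tsymbaliuk \cite{FT}, whose category $\mathcal{O}$ is studied in \cite{H2,VV}. These results concern ideals of a prescribed form. To our knowledge the primitive spectrum of $\U_q(L\Glie)$ has not been determined, even for $\Glie=sl_2$.

We determine it for every $\Glie$. Let $\U_\nu$ be the quantum loop algebra shifted by a coweight $\nu$. To a simple finite dimensional $\U_\nu$-module $M$, with $\nu=\sum_i n_i\alpha_i^\vee$, we attach an ideal of $\U_q(L\Glie)=\U_0$. We prove that these ideals are exactly the nonzero primitive ideals, and that two of them coincide only if the modules differ by explicit signs. The quotient has Gelfand-Kirillov dimension $2\sum_i n_i$ and Goldie rank $\dim M$. Since the modules $M$ are classified in \cite{H2}, the list is explicit. The same result holds for every $\U_\mu$ (theorem \ref{main}). We do not treat a nontrivial central charge, the inclusions between primitive ideals, or the analog of Duflo's theorem.

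The method comes from Hernandez \cite{H1}. There a formal parameter gives a meaning to the infinite sums in the Drinfel'd coproduct, and modules are recovered by specializing forms. Here the formal parameter becomes a generator of a quantum torus, and the coproduct is applied to ideals.

Several ideas have other sources. The representation in a quantum torus is the simplest of the difference representations of \cite{GKLO,FT}. Conjugating the Drinfel'd coproduct into a finite one is done for Yangians in \cite{GTLW}. Theorem \ref{loc} is a trigonometric analog of the localization theorem of Kamnitzer, Pham and Weekes \cite{KPW} for shifted Yangians, with a different proof. Studying prime ideals by splitting off quantum tori is in the tradition of \cite{Jo,Ca}.

The plan is as follows.

\noindent Section \ref{bck} contains the results that we quote. In section \ref{ind} we define an induction of ideals, state the classification, and prove that induced ideals separate the elements of $\U_\mu$ (lemma \ref{sep}).

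\noindent In section \ref{locsec} we prove the localization theorem. It implies that a prime ideal is induced as soon as one Drinfel'd generator is regular in the quotient (proposition \ref{step}).

\noindent In section \ref{primesec} we treat the prime ideals for which no generator is regular, and we deduce the structure of all nonzero prime ideals (theorem \ref{prime}). The classification is proved in section \ref{prim}, which ends with an example.

\section{Background}\label{bck}

\subsection{Notation}
Let $I$ index the simple roots $\alpha_i$ of $\Glie$, let $C_{i,j}=\alpha_j(\alpha_i^\vee)$, and let $B_{i,j}=r_iC_{i,j}$ be the symmetrized Cartan matrix. Put $q_i=q^{r_i}$. The matrices $([mB_{i,j}]_q)_{i,j}$ are invertible for $m\neq 0$. The height of $\beta\in Q^+=\sum_i\NN\alpha_i$ is $|\beta|$. For $n\in\NN^I$ we put $\alpha_n^\vee=\sum_i n_i\alpha_i^\vee$ and $|n|=\sum_i n_i$. We write $\delta(z)=\sum_{r\in\ZZ}z^r$.

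Ideals are two-sided. A simple module over a $\CC$-algebra of countable dimension has only scalar endomorphisms (Dixmier's lemma).

\subsection{Shifted quantum loop algebras}

\begin{defi}[\cite{FT,H2}]
For a coweight $\mu$, the algebra $\U_\mu$ has commuting generators $k_i^{\pm1}$, $h_{i,m}$ $(i\in I$, $m\neq 0)$ and generators $x_{i,r}^\pm$ $(i\in I$, $r\in\ZZ)$. The relations are
\begin{gather}
k_ix_{j,r}^\pm k_i^{-1}=q^{\pm B_{i,j}}x_{j,r}^\pm,\qquad [h_{i,m},x_{j,r}^\pm]=\pm\tfrac1m[mB_{i,j}]_q\,x_{j,r+m}^\pm,\label{hx}\\
[x_{i,r}^+,x_{j,r'}^-]=\delta_{i,j}\,\frac{\phi^+_{i,r+r'}-\phi^-_{i,r+r'}}{q_i-q_i^{-1}},\label{pm}\\
x_{i,r+1}^\pm x_{j,r'}^\pm-q^{\pm B_{i,j}}x_{i,r}^\pm x_{j,r'+1}^\pm=q^{\pm B_{i,j}}x_{j,r'}^\pm x_{i,r+1}^\pm-x_{j,r'+1}^\pm x_{i,r}^\pm,\label{quad}
\end{gather}
and the usual affine quantum Serre relations. Here $\phi_i^\pm(z)=\sum_m\phi^\pm_{i,m}z^m$ is given by
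\begin{align*}
\phi_i^+(z)&=k_i\exp\Big((q-q^{-1})\sum_{m>0}h_{i,m}z^m\Big),\\
\phi_i^-(z)&=k_i^{-1}z^{\alpha_i(\mu)}\exp\Big(-(q-q^{-1})\sum_{m>0}h_{i,-m}z^{-m}\Big).
\end{align*}
\end{defi}

Thus $\U_0=\U_q(L\Glie)$. Compared with \cite{FT,H2}, we have set the central elements $\phi^+_{i,0}\phi^-_{i,\alpha_i(\mu)}$ equal to $1$. With $x_i^\pm(z)=\sum_r x_{i,r}^\pm z^r$, relation (\ref{hx}) reads
\begin{equation}\label{phix}
\phi_i^\epsilon(z)x_j^\pm(z')=\frac{q^{\pm B_{i,j}}z'-z}{z'-q^{\pm B_{i,j}}z}\,x_j^\pm(z')\phi_i^\epsilon(z).
\end{equation}

There is a triangular decomposition $\U_\mu\simeq\N^-\otimes\Ha\otimes\N^+$, and also in the opposite order \cite{H1,FT}. Here $\Ha=\CC[k_i^{\pm1},h_{i,m}]$, and the algebra $\N^\pm$ generated by the $x^\pm_{i,r}$ does not depend on $\mu$. We write $\N^\pm_\beta$ for its component of weight $\pm\beta$, and $\N^\pm(i)=\bigoplus_k\N^\pm_{k\alpha_i}$. Every ideal is graded by weights, because it is stable under conjugation by the $k_i$.

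We use three kinds of symmetries of $\U_\mu$.
\begin{itemize}
\item The antiautomorphism $\omega$ exchanges $x^+_{j,r}$ and $x^-_{j,r}$ and fixes $\Ha$.
\item For $(m_j)\in\ZZ^I$, the \emph{translation} $x_j^\pm(z)\mapsto z^{\pm m_j}x_j^\pm(z)$ fixes $\Ha$.
\item For $i\in I$, the involution $\sigma_i$ multiplies $k_j$ and $x^+_{j,r}$ by $(-1)^{C_{i,j}}$, and fixes the $h_{j,m}$ and the $x^-_{j,r}$.
\end{itemize}

\subsection{Reminder: symbols}
Given a word $j_1,\dots,j_k$ of weight $\beta$, we identify $x^\pm_{j_1,r_1}\cdots x^\pm_{j_k,r_k}$ with the monomial $X_1^{r_1}\cdots X_k^{r_k}$, where $X_a$ has color $j_a$. Let $S_\beta$ be the ring of Laurent polynomials in these variables which are symmetric in each color. By (\ref{hx}), the operators $[h_{i,m},\cdot]$ act on $\N_\beta^\pm$ through linear combinations of power sums, and these generate $S_\beta$. So $\N^\pm_\beta$ is a finitely generated $S_\beta$-module, whose submodules are the subspaces stable under $[\Ha,\cdot]$.

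The \emph{symbol} of $x^\pm_{j_1,r_1}\cdots x^\pm_{j_k,r_k}$ is the symmetrization, color by color, of
$$X_1^{r_1}\cdots X_k^{r_k}\prod_{a<b}\frac{q^{\pm B_{j_a,j_b}}X_a-X_b}{X_a-X_b}.$$
We quote the shuffle realization in the following form (see \cite{Gr,NT}, and \cite{Ne} for $q\in\CC^*$).

\begin{thm}\label{symb}
The symbol is a well defined injective $S_\beta$-linear map on $\N_\beta^\pm$. For $\beta=k\alpha_i$ its image is $S_\beta$.
\end{thm}

For $f=\sum_r f_rX^r\in\CC[X^{\pm1}]$ put $x_i^\pm[f]=\sum_rf_rx^\pm_{i,r}$. The symbol of $x_i^\pm[f]^k$ is a nonzero multiple of $f(X_1)\cdots f(X_k)$. Hence \emph{these powers span} $\N^\pm_{k\alpha_i}$.

\subsection{Reminder: highest weight modules}
A character $\psi$ of $\Ha$ is recorded by the series $\psi_i^\pm(z)=\psi(\phi_i^\pm(z))$. There is a unique simple $\U_\nu$-module $L(\psi)$ generated by a vector which is killed by the $x^+_{i,r}$ and on which $\Ha$ acts by $\psi$. The next result is \cite[Theorem 6.4]{H2}. We use it only to make our parameter set explicit.

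\begin{thm}\label{fd}
$\U_\nu$ has nonzero finite dimensional modules only if $\nu$ is dominant. The simple ones are the $L(\psi)$ such that each $\psi_i^\pm(z)$ is the expansion of a function $R_i(z)P_i(zq_i^{-1})/P_i(zq_i)$, where $R_i,P_i$ are polynomials, nonzero at $0$, and $\deg R_i=\alpha_i(\nu)$.
\end{thm}

\section{Drinfel'd coproduct and induction of ideals}\label{ind}

\subsection{Definition}
Fix $i\in I$. Let $\D_i$ be the quantum torus generated by $s^{\pm1},y^{\pm1}$ with $sy=q_iys$, and put $w=-q_i^{-1}s^2$. Define
$$\theta_{i,i}(z)=\frac{s^2}{(1-wz)(1-q_i^2wz)},\qquad \theta_{i,j}(z)=s^{C_{i,j}}\prod_{l=1}^{-C_{i,j}}(1-q_i^{C_{i,j}+2l}wz)\quad(j\neq i).$$
Let $\theta_{i,j}^\pm(z)$ be the expansion in powers of $z^{\pm1}$, and put $\kappa=(1-q_i^2)^{-1}(q_i-q_i^{-1})^{-1}$. We have
\begin{gather}
y\,\theta_{i,j}(z)\,y^{-1}=\frac{1-q^{B_{i,j}}wz}{q^{B_{i,j}}-wz}\,\theta_{i,j}(z),\label{theta}\\
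\theta^+_{i,i}(z)-\theta^-_{i,i}(z)=\frac{s^2}{1-q_i^2}\big(\delta(wz)-q_i^2\delta(q_i^2wz)\big).\notag
\end{gather}
It follows that there is a morphism $\U_{-\alpha_i^\vee}\to\D_i$ given by
$$\phi_j^\pm(z)\mapsto\theta^\pm_{i,j}(z),\quad x_j^+(z)\mapsto\delta_{i,j}\delta(wz)y,\quad x_j^-(z)\mapsto\delta_{i,j}\kappa\,y^{-1}s^2\delta(wz).$$

The deformed Drinfel'd coproduct of \cite[section 6]{H1} is defined for shifted algebras of finite type (see \cite[section 5]{H2} and \cite[section 10]{FT}). It is the morphism $\U_{\mu_1+\mu_2}\to(\U_{\mu_1}\otimes\U_{\mu_2})((u))$ such that
\begin{align*}
\phi_j^\pm(z)&\mapsto\phi_j^\pm(z)\otimes\phi_j^\pm(zu),\\
x_j^+(z)&\mapsto x_j^+(z)\otimes1+\phi_j^-(z)\otimes x_j^+(zu),\\
x_j^-(z)&\mapsto 1\otimes x_j^-(zu)+x_j^-(z)\otimes\phi_j^+(zu).
\end{align*}
We send the first factor to $\D_i$. In the infinite sums each new power of $u$ then comes with a power of $w^{-1}$, so we can set $u=1$.

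For an algebra $A$ graded by weights, put $\E_i(A)=A((s^{-1}))[y^{\pm1}]$. Here $s,y$ commute with $A$, and each series involves finitely many weights. Writing $\U'=\U_{\mu+\alpha_i^\vee}$, we have obtained a morphism $\Delta_i:\U_\mu\to\E_i(\U')$ with
\begin{equation}\label{Delta}
\begin{aligned}
\Delta_i(\phi_j^\pm(z))&=\theta^\pm_{i,j}(z)\phi_j^\pm(z),\\
\Delta_i(x_j^+(z))&=\delta_{i,j}\delta(wz)y+\theta^-_{i,j}(z)x_j^+(z),\\
\Delta_i(x_j^-(z))&=x_j^-(z)+\delta_{i,j}\kappa\,y^{-1}s^2\delta(wz)\phi_i^+(w^{-1}).
\end{aligned}
\end{equation}

\begin{defi}
For an ideal $J$ of $\U_{\mu+\alpha_i^\vee}$, the induced ideal $\Ind_i(J)$ is the kernel of the map $\U_\mu\to\E_i(\U_{\mu+\alpha_i^\vee}/J)$ defined by $\Delta_i$.
\end{defi}

\begin{prop}\label{comm}
i) $\Ind_i$ commutes with the translations and with the $\sigma_j$.

ii) There is a translation $\tau$ such that $\omega\Ind_i(\omega J)=\Ind_i(\tau J)$ for all $J$.

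iii) $\Ind_i\Ind_j=\Ind_j\Ind_i$.
\end{prop}

\demo i) By (\ref{Delta}), $\Delta_i$ is equivariant if we let the translation $(m_j)$ multiply $y$ on the left by $w^{-m_i}$, and let $\sigma_j$ multiply $y$ by $(-1)^{C_{j,i}}$.

ii) Extend $\omega$ to $\E_i(\U')$ by $s\mapsto s$, $y\mapsto y^{-1}$. The morphism $\Delta_i^{op}=\omega\Delta_i\omega$ agrees with $\Delta_i$ on $\Ha$, and
\begin{align*}
\Delta_i^{op}(x_j^+(z))&=x_j^+(z)+\delta_{i,j}\kappa s^2\delta(wz)\phi_i^+(w^{-1})y,\\
\Delta_i^{op}(x_j^-(z))&=\delta_{i,j}y^{-1}\delta(wz)+\theta^-_{i,j}(z)x_j^-(z).
\end{align*}
By (\ref{phix}) and (\ref{theta}), there is an automorphism $\Gamma$ of $\E_i(\U')$ which fixes $s$ and $\Ha$ and satisfies
$$\Gamma(x_j^\pm(z))=\theta^-_{i,j}(z)^{\mp1}x_j^\pm(z),\qquad\Gamma(y)=\kappa s^2\phi_i^+(w^{-1})y.$$
We have $\Gamma\Delta_i=\Delta_i^{op}$.

Now $\theta^-_{i,j}(z)$ is a monomial in $s,z$ times a series in $(wz)^{-1}$ with constant term $1$. So on $\U'((s^{-1}))$, the map $\Gamma$ is the composite of a translation, of a rescaling of the weight components, and of the conjugation by the exponential of an element of $w^{-1}\Ha[[w^{-1}]]$. The last two preserve $J((s^{-1}))$ for every ideal $J$. This proves ii).

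iii) Compare the two composites of $\Delta_i$, with variables $s_1,y_1$, and $\Delta_j^{op}$, with variables $s_2,y_2$. On generators they are given by the same formulas, except that rational functions of $w_1/w_2$ are expanded in opposite directions. These formulas make sense over the ring
$$A[[s_1^{-1},s_2^{-1}]][s_1,s_2][(w_1-q^mw_2)^{-1},\,m\in\ZZ],\qquad A=\U_{\mu+\alpha_i^\vee+\alpha_j^\vee}/J.$$
This ring embeds in both rings of iterated Laurent series, so the two composites have the same kernel. Thus $\Ind_i$ commutes with $\omega\Ind_j\omega$, and we conclude by i) and ii).\qed

\subsection{Statement}
For $n\in\NN^I$ we can now put $\Ind_n=\prod_i\Ind_i^{n_i}$. If $M$ is a simple finite dimensional $\U_{\mu+\alpha_n^\vee}$-module, we define the ideal
$$J(n,M)=\Ind_n(\Ann M)\subset\U_\mu.$$

\begin{thm}\label{main}
Let $\mu$ be any coweight.

i) The zero ideal of $\U_\mu$ is primitive. The nonzero primitive ideals of $\U_\mu$ are exactly the $J(n,M)$.

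ii) $J(n,M)=J(n',M')$ if and only if $n=n'$ and $M'$ is isomorphic to the twist of $M$ by a product of involutions $\sigma_i$ with $n_i>0$.

iii) $\U_\mu/J(n,M)$ has Gelfand-Kirillov dimension $2|n|$. It is a left order in the algebra of matrices of size $\dim M$ over the skew field of a quantum torus. In particular its Goldie rank is $\dim M$.
\end{thm}

Take $\mu=0$. A nonzero dominant element of the coroot lattice has all its coordinates $n_i$ positive. So the primitive ideals of $\U_q(L\Glie)$ which are nonzero and of infinite codimension correspond to the characters $\psi$ of theorem \ref{fd} with $\nu\neq0$ in the coroot lattice, modulo the signs $(\psi_j)_j\mapsto((-1)^{C_{i,j}}\psi_j)_j$. Such an ideal is completely prime exactly when all the $\psi_j$ are polynomials, since this is the condition for $\dim L(\psi)=1$.

\subsection{Separation}

\begin{lem}\label{sep}
Let $v\in\U_\mu$ be nonzero. There is $K$ such that $v\notin\Ind_n(J)$ whenever $J$ is a proper ideal and all $n_i\geq K$. In particular $\Ind_n(0)=0$ for all $n$, and $\Delta_i$ is injective.
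\end{lem}

\demo The ideal $\Ind_n(J)$ is the kernel modulo $J$ of a composite $\Delta$ of $|n|$ maps (\ref{Delta}), with variables $s_a,y_a,w_a$ of color $i_a$. In $\Delta(x_j^+(z))$ the terms containing a variable $y_a$ are the $\delta(w_az)Y_a^+$ with $i_a=j$. In $\Delta(x_j^-(z))$ they are the $Y_a^-\delta(w_az)$. Here $Y_a^\pm$ is the product of $y_a^{\pm1}$ and an invertible series with coefficients in $\Ha$.

Decompose $v$ in $\bigoplus\N^-_\beta\otimes\Ha\otimes\N^+_\gamma$, and choose a nonzero component $\sum_cF_ch_cE_c$ with $|\beta|+|\gamma|$ maximal. For $K$ large we can choose disjoint sets of indices $a$, say $\mathcal A^-$ and $\mathcal A^+$, whose colors add up to $\beta$ and $\gamma$. Consider the coefficient of $\prod_{a\in\mathcal A^-}y_a^{-1}\prod_{a\in\mathcal A^+}y_a$ in $\Delta(v)$.

By maximality only the chosen component contributes, and each of its letters $x^\pm$ contributes a different $Y_a^\pm$. Relation (\ref{quad}) says that exchanging $Y_a^\pm$ and $Y_b^\pm$ produces the same rational factor as in the definition of symbols. So the coefficient is an invertible series times
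\begin{equation}\label{coef}
\sum_c\overline F_c(w_{\mathcal A^-})\,\Delta(h_c)\,\overline E_c(w_{\mathcal A^+}),
\end{equation}
where the bar denotes the symbol.

Suppose $v\in\Ind_n(J)$. As $J$ is proper and $\Ha$ has countable dimension, there is a character $\chi$ of $\Ha$ vanishing on $J\cap\Ha$. Then $\chi$ kills (\ref{coef}). From the formulas for $\theta_{i,j}$ we get
$$\chi\Delta(k_j)=\chi(k_j)\prod_as_a^{C_{i_a,j}},\qquad \chi\Delta(h_{j,m})=\chi(h_{j,m})+\sum_a\frac{q_{i_a}^m[C_{i_a,j}]_{q_{i_a}^m}}{m(q-q^{-1})}\,w_a^m .$$
The matrices $(C_{i,j})$ and $([C_{i,j}]_{q_i^m})$ are invertible, and the $h_c$ involve finitely many generators of $\Ha$. If $K$ is large enough, depending only on $v$, the images of these generators are algebraically independent over the field generated by the $w_a$ with $a\in\mathcal A^-\cup\mathcal A^+$. Hence $\sum_c\overline F_c\otimes h_c\otimes\overline E_c=0$, which contradicts theorem \ref{symb}.

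The last assertion follows since $\Ind_n(0)\subset\Ind_{n+n'}(0)$ for all $n'$.\qed

\section{Localization}\label{locsec}

\subsection{The Ore property}
We embed $\E_i(\U')$ in the ring $\hat\E=\U'((s^{-1}))((y^{-1}))$. Each $\Delta_i(x^+_{i,r})$ has leading term $w^ry$, so it is invertible in $\hat\E$.

\begin{lem}\label{ore}
Let $x=x^\pm_{i,r}$ and $v\in\U_\mu$. There is a relation $\sum_{k=0}^mc_kx^kvx^{m-k}=0$ with $c_k\in\CC$ and $c_0c_m\neq0$.
\end{lem}

\demo Using $\omega$ we may take $x=x^+_{i,r}$. View $\U_\mu$ in $\hat\E$, and call an element finite if its conjugates by the powers of $x$ span a finite dimensional space. We must show that all elements of $\U_\mu$ are finite. Finite elements form a subalgebra, and $v$ is finite as soon as $xvx^{-1}-v$ is.

The elements $x^{\pm1}$, $k_j^{\pm1}$ and $x^+_{i,r\pm1}$ are eigenvectors for the conjugation, the last ones by (\ref{quad}). Since $xh_{j,m}x^{-1}-h_{j,m}\in\CC x^+_{i,r+m}x^{-1}$, the $h_{i,\pm1}$ are finite. Taking commutators, all $x^+_{i,r'}$ are finite, and then so are all $h_{j,m}$. The $x^-_{j,r'}$ are finite by (\ref{pm}), and the $x^+_{j,r'}$ with $j\neq i$ by the Serre relations.\qed

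\medskip
The relation gives $x^{N+m}v\in\U_\mu x^N$ and $vx^{N+m}\in x^N\U_\mu$. So the powers of $x$ form an Ore set. In a quotient $A$ of $\U_\mu$, it also shows that an element is killed by a power of $x$ on the left if and only if it is on the right. These elements form an ideal of $A$, the \emph{$x$-torsion}. We say that $x$ is \emph{regular} in $A$ if this ideal is zero.

\subsection{The localization theorem}
Let $g$ be the involution of $\D_i\otimes\U'$ which sends $s$ to $-s$, fixes $y$, and acts by $\sigma_i$ on $\U'$. Let $\Lo$ be its fixed subalgebra, so that $\D_i\otimes\U'=\Lo\oplus\Lo s$. Put $t=y\cdot wy$.

\begin{thm}\label{loc}
There is an injective morphism $\Phi_i:\U_\mu\to\D_i\otimes\U'$ such that:

i) $\Phi_i(x^+_{i,0})=y$, $\Phi_i(x^+_{i,1})=wy$, and $\Ind_i(J)=\Phi_i^{-1}(\D_i\otimes J)$ for all $J$;

ii) $\Lo=\bigcup_Nt^{-N}\Phi_i(\U_\mu)$;

iii) $1\otimes\N^+(i)\subset\bigcup_Nt^{-N}\Phi_i(\N^+(i))$;

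iv) $\Phi_i$ commutes with $\sigma_j$, acting on $\D_i$ by $s\mapsto s$, $y\mapsto(-1)^{C_{j,i}}y$.
\end{thm}

\demo \emph{The gauge transformation.} Put $Y=\Delta_i(x^+_{i,0})$ and $W=\Delta_i(x^+_{i,1})Y^{-1}$. Then $W=w+O(y^{-1})$, and $WY=q_i^2YW$ by (\ref{quad}).

We look for $\Theta=1+\sum_{k>0}\vartheta_ky^{-k}$ with $W\Theta=\Theta w$. The coefficient of $y^{-k}$ in this equation expresses $(1-q_i^{2k})w\vartheta_k$ in terms of the previous $\vartheta_l$. So there is a unique solution, and $\vartheta_k\in\N^+(i)((w^{-1}))$. Define
$$\Phi_i(v)=\Theta^{-1}\Delta_i(v)\Theta\in\hat\E.$$
We have $w\,\Theta^{-1}Y\Theta=q_i^2\,\Theta^{-1}Y\Theta\,w$, so $\Theta^{-1}Y\Theta$ is homogeneous of degree $1$ in $y$. Hence it equals $y$, and $\Phi_i(x^+_{i,1})=wy$.

Conjugation by $y$ and by $wy$ multiplies $s^ay^b$ by $q_i^{-a}$ and by $q_i^{2b-a}$ respectively. By lemma \ref{ore}, $\Phi_i(v)$ is finite for both conjugations. So only finitely many $s^ay^b$ occur in it, that is, $\Phi_i(v)\in\D_i\otimes\U'$. Conjugation by $\Theta$ preserves the series with coefficients in $J$, and i) follows. By uniqueness, $\Theta$ is fixed by $g$ and by the $\sigma_j$. With (\ref{Delta}) this gives iv) and $\Phi_i(\U_\mu)\subset\Lo$.

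\emph{Two remarks.} (a) A subspace of $\D_i\otimes\U'$ which is stable under conjugation by $y$ and $w$ contains the components $s^ay^b\otimes v$ of its elements.

(b) Conjugation by $t$ is locally finite, so $tvt^{-1}$ is a combination of the $t^{-k}vt^k$ with $k\geq0$. Let $R$ be a subalgebra containing $y$ and $wy$. Then $R^e=\bigcup_Nt^{-N}R$ is a subalgebra containing $y^{\pm1}$ and $w^{\pm1}$. For an ideal $J$ of $R$, the set $J^e=\bigcup_Nt^{-N}J$ is an ideal of $R^e$.

\emph{Proof of iii).} Let $\xi_r$ be the coefficient of $y^0$ in $\Phi_i(x^+_{i,r})$. Expanding the conjugation by $\Theta$, we find
$$\sum_r\xi_rz^r=\theta^-_{i,i}(z)x_i^+(z)+\delta(wz)\,y\vartheta_1y^{-1}-\delta(q_i^2wz)\,\vartheta_1 .$$
Multiplication by $(1-wz)(1-q_i^2wz)$ turns the right side into $s^2x_i^+(z)$. Since $\xi_0=\xi_1=0$, we get $\xi_2=s^2x^+_{i,2}$. By (a), the algebra $\Phi_i(\N^+(i))^e$ contains $1\otimes x^+_{i,2}$.

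This algebra is stable under commutators with $\Phi_i(h_{i,\pm1})$. The latter element is $h_{i,\pm1}$ plus a multiple of $w^{\pm1}$ plus terms of negative degree in $y$. By (a) again, the algebra contains all $1\otimes x^+_{i,r}$.

\emph{Proof of ii).} For $\epsilon=0,1$ let $V_\epsilon$ be the space of $v\in\U'$ with $s^\epsilon\otimes v\in\Phi_i(\U_\mu)^e$. Then $\sigma_i$ acts on $V_\epsilon$ by $(-1)^\epsilon$, and $V=V_0+V_1$ is a subalgebra. It suffices to show $V=\U'$.

Let $v$ be one of $\phi^\pm_{j,m}$, $x^-_{j,r}$, or $x^+_{j,r}$ with $j\neq i$. Then $\Delta_i(v)$ contains no positive power of $y$, so $\Phi_i(v)$ and $\Delta_i(v)$ have the same coefficient of $y^0$. By (\ref{Delta}) and (a), $V$ contains the corresponding generators of $\U'$. It contains the $x^+_{i,r}$ by iii).\qed

\medskip
We identify $\U_\mu$ with its image, so that $t=x^+_{i,0}x^+_{i,1}$. By (a), every ideal of $\Lo$ is stable under conjugation by $s$, and every ideal of $\D_i\otimes\U'$ has the form $\D_i\otimes J'$. So for an ideal $J$ of $\U_\mu$ we can define an ideal $\Res_i(J)$ of $\U'$ by
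$$J^e\oplus J^es=\D_i\otimes\Res_i(J).$$

\begin{cor}\label{res}
i) $\Ind_i\Res_i(J)=\{v\in\U_\mu\mid t^Nv\in J\text{ for some }N\}$.

ii) If $J\cap\N^+(i)=0$, then $\Res_i(J)\cap\N^+(i)=0$.

iii) $\Ind_i(\sigma_iJ')=\Ind_i(J')$ and $\Res_i\Ind_i(J')=J'\cap\sigma_iJ'$.

iv) If $J'$ is primitive, then so is $\Ind_i(J')$.
\end{cor}

\demo We have $\Lo\cap(\D_i\otimes\Res_i(J))=J^e$. This gives i), and with theorem \ref{loc} iii) it gives ii). For iii), note that $\Ind_i(J')^e=\Lo\cap(\D_i\otimes J')$. The coefficients of its elements span the sum of the eigenspaces of $\sigma_i$ in $J'$, which is $J'\cap\sigma_iJ'$.

For iv), let $V'$ be a simple module with annihilator $J'$. The $\D_i$-module $Z=\D_i/\D_i(sy-1)$ is simple, and $t$ is diagonalizable on it. The module $V=Z\otimes V'$ is simple, with annihilator $\D_i\otimes J'$. It is finitely generated over $\Lo$, so it has a maximal $\Lo$-submodule $V_1$, and $V_1\cap sV_1=0$. Since ideals of $\Lo$ are stable under conjugation by $s$, the modules $V/V_1$ and $V$ have the same annihilator in $\Lo$. As $t$ is diagonalizable and invertible on $V/V_1$, every $\U_\mu$-submodule of $V/V_1$ is an $\Lo$-submodule. So $V/V_1$ is a simple $\U_\mu$-module with annihilator $\Ind_i(J')$.\qed

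\subsection{Regular generators}

\begin{lem}\label{reg}
Let $A$ be a prime algebra and $x,h,c\in A$, with $c$ invertible, $[h,x]=c$ and $xc=pcx$, where $p\in\CC^*$ is not a root of unity. Suppose that every element of $T=\{b\mid x^Nb=0\text{ for some }N\}$ is killed on the right by a power of $x$. Then $T=0$.
\end{lem}

\demo We have $[h,x^N]=(1+p+\dots+p^{N-1})\,cx^{N-1}$. So if $x^Nb=0$, then $c^{-1}hb\in T$, and $b+\lambda xc^{-1}hb$ is killed by $x^{N-1}$ for a suitable scalar $\lambda$. By induction on $N$ we get $T=xT$. For $b,b'\in T$, write $b'=x^Nb''$ with $N$ large; then $bb'=0$. Thus $T$ is a right ideal of square zero.\qed

\begin{prop}\label{step}
Let $\p$ be a prime ideal of $\U_\mu$. Suppose that some $x^\pm_{i,r}$ is regular in $\U_\mu/\p$, or that $\alpha_i(\mu)<0$. Then $\p=\Ind_i(\q)$ for a prime ideal $\q$.
\end{prop}

\demo Put $A=\U_\mu/\p$. If $\alpha_i(\mu)<0$, then $[x^+_{i,0},x^-_{i,0}]$ is a nonzero multiple of $k_i$, so $x^+_{i,0}$ is regular by lemma \ref{reg}. By proposition \ref{comm} ii), we may therefore assume that some $x^+_{i,r}$ is regular.

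Apply lemma \ref{reg} in the prime algebra $A[(x^+_{i,r})^{-1}]$, with $x=x^+_{i,r\pm1}$, $c=x^+_{i,r}$, and $h$ a multiple of $h_{i,\mp1}$. It shows that $x^+_{i,r\pm1}$ is regular. By induction $x^+_{i,0}$ and $x^+_{i,1}$ are regular, so $\p=\Ind_i\Res_i(\p)$ by corollary \ref{res}.

By theorem \ref{loc} i), $\Ind_i$ commutes with increasing unions. So there is an ideal $\q$ maximal among those with $\Ind_i(\q)=\p$. It is prime, because $\Ind_i(J)\Ind_i(J')\subset\Ind_i(JJ')$.\qed

\begin{prop}\label{finite}
Let $J$ be a nonzero ideal of $\U_\mu$.

i) There are only finitely many $n$ such that $J\subset\Ind_n(J')$ for a proper ideal $J'$.

ii) $J\cap\N^\pm(i)\neq0$ for all $i\in I$ and both signs.
\end{prop}

\demo i) We may enlarge $J'$ to a prime ideal. If $\nu=\mu+\alpha_n^\vee$ satisfies $\alpha_j(\nu)<0$, proposition \ref{step} allows us to increase $n_j$ by $1$. This process stops, since $\nu$ stays below any dominant coweight which was above it at the start.

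So if the set of such $n$ is infinite, it contains infinitely many $n$ with $\mu+\alpha_n^\vee$ dominant. The inverse of the Cartan matrix has positive entries, so $\min_in_i$ is unbounded on these $n$. This contradicts lemma \ref{sep}.

ii) If $J\cap\N^+(i)=0$, corollary \ref{res} shows that $\Res_i^N(J)$ is proper and that $J\subset\Ind_i^N\Res_i^N(J)$ for every $N$. This contradicts i). For the other sign apply $\omega$.\qed

\section{Prime ideals}\label{primesec}

\subsection{Technical lemmas}

\begin{lem}\label{window}
Let $J$ be a nonzero ideal of $\U_\mu$. There is $R$ with the following property. If the $x^\pm_{i,r}$ with $|r|\leq R$ act locally nilpotently on a $\U_\mu/J$-module $V$, then each $v\in V$ is killed by $\N^\pm_{k\alpha_i}$ for large $k$.
\end{lem}

\demo Fix $i$ and a sign, and write $x_r=x^\pm_{i,r}$, $\N_k=\N^\pm_{k\alpha_i}$ and $p=q_i^{\pm2}$. By proposition \ref{finite} and theorem \ref{symb}, there are $k\geq1$ and a nonzero $F\in S_{k\alpha_i}$ with $F\cdot\N_k\subset J$. Let $\mathcal V$ be the span of the $x_r$ with $|r|\leq R$. We claim that for $R$ large
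\begin{equation}\label{win}
\N_k\subset J+\N_{k-1}\mathcal V .
\end{equation}

Let $\xi$ be a linear form vanishing on the right side, and put $\Xi(r_1,\dots,r_k)=\xi(x_{r_1}\cdots x_{r_k})$. Let $X_a$ act on functions on $\ZZ^k$ by the shift $r_a\mapsto r_a+1$. Then $F\Xi=0$, and $\Xi$ vanishes when $|r_k|\leq R$. By (\ref{quad}), the function
$$\Xi_j=\prod_{j\leq a<b\leq k}(X_a-pX_b)\,\Xi$$
is antisymmetric in $r_j,\dots,r_k$. So it vanishes as soon as $|r_b|\leq R-k$ for some $b\geq j$.

First we show $\Xi_1=0$. Otherwise its support meets an open orthant. Choose a linear form $\ell$ which is injective on $\ZZ^k$ and whose coefficients have the signs of this orthant. Let $r$ be the point of the support in the orthant with $\ell(r)$ minimal, and let $X^m$ be the monomial of $F$ with $\ell(m)$ maximal. The equation $(F\Xi_1)(r-m)=0$ expresses $\Xi_1(r)$ through values at points with smaller $\ell$. All $|r_a|$ exceed $R-k$, so for $R$ large in terms of $F$ these points lie in the same orthant. This is a contradiction.

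Next, $\Xi_j=\prod_{b>j}(X_j-pX_b)\,\Xi_{j+1}$. The operator $X_j-pX_b$ is injective on functions which vanish on the hyperplane $r_b=0$, and the other factors preserve this vanishing. So $\Xi_j=0$ implies $\Xi_{j+1}=0$. Finally $\Xi=\Xi_k=0$, which proves (\ref{win}).

Iterating (\ref{win}) gives $\N_{k-1+l}\subset J+\N_{k-1}\mathcal V^l$. By (\ref{quad}), $\mathcal V^l$ is spanned by ordered monomials in $x_{-R},\dots,x_R$. By local nilpotency only finitely many ordered monomials act nontrivially on $v$. So $\mathcal V^lv=0$ for $l$ large.\qed

\medskip
The next lemma is a loop analog of a spanning property of monomials in $\U_q(\Glie)^-$ (see \cite{Re}). The proof combines the classical argument for Demazure modules with the specialization of a form.

\begin{lem}\label{dem}
If $(i_1,\dots,i_L)$ is a reduced word for the longest element of the Weyl group, then $\N^\pm=\N^\pm(i_1)\cdots\N^\pm(i_L)$.
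\end{lem}

\demo Using $\omega$ it is enough to treat $\N^-$, and we may take $\mu=0$. Let $P$ be the right side and fix $\beta$. Then $P_\beta$ is an $S_\beta$-submodule of $\N^-_\beta$. By Nakayama's lemma it suffices to prove $\N^-_\beta=P_\beta+\m\N^-_\beta$ for each maximal ideal $\m$ of $S_\beta$.

\emph{Rank one.} Let $\pi$ be a monic polynomial of degree $d$ with $\pi(0)\neq0$. Let $\mathfrak a_k(\pi)\subset S_{k\alpha_i}$ be the ideal generated by the coefficients of the remainder of $\pi(X)$ modulo $\prod_{a\leq k}(X-X_a)$. We construct a highest weight $\U_{q_i}(Lsl_2)$-module whose generator has annihilator $\mathfrak I_i=\bigoplus_k\mathfrak a_k(\pi)\cdot\N^-_{k\alpha_i}$ in $\N^-(i)$. (It is the Weyl module of \cite{CP2}.)

Over $\CC(a_1,\dots,a_d)$, take the tensor product of the two dimensional modules with $x^-_{i,r}v_0=a_l^rv_1$, for $l=1,\dots,d$. It is simple \cite{CP}; let $v$ be its highest vector. On the weight space generated by $\N^-_{k\alpha_i}v$, the ring $S_{k\alpha_i}$ acts diagonally, by evaluation at the subsets of size $k$ of $\{a_1,\dots,a_d\}$.

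Let $\Lambda$ be the ring of symmetric Laurent polynomials in the $a_l$. Then $\Lambda\N^-(i)v$ is a $\Lambda$-form. By theorem \ref{symb}, its part of degree $k$ is the image of $\Lambda\otimes S_{k\alpha_i}$ under evaluation at $a_1,\dots,a_k$. This is the ring of Laurent polynomials symmetric in $a_1,\dots,a_k$ and in $a_{k+1},\dots,a_d$, that is, the coordinate ring of the factorizations of $\prod_l(X-a_l)$ with a monic factor of degree $k$. Specializing $\prod_l(X-a_l)$ to $\pi$ gives the required module.

\emph{General rank.} Take the Verma module of $\U_0$ whose highest weight at each node $i$ is that of the rank one module, and call its generator $v$. Each $\mathfrak I_iv$ is stable under $\Ha$ and $\N^+$. So $W=\N^-v/\sum_i\N^-\mathfrak I_iv$ is a $\U_0$-module.

The $x^-_{i,0}$ are nilpotent on $v$, so $W$ is integrable over $\U_q(\Glie)$. Hence it has an extremal vector $v'$ of lowest weight, which lies in $Pv$ and generates $W$. So $W=\N^+\Ha v'$. If a subspace $V$ is stable under $\Ha$ and $\N^+$, then so is $\N^-(i)V$. Thus $Pv$ is stable under $\Ha$ and $\N^+$, and $W=Pv$. In other words,
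$$\N^-=P+\sum_i\N^-\mathfrak I_i .$$

Finally, the quotient of $\CC[X_1^{\pm1},\dots,X_{|\beta|}^{\pm1}]$ by the ideal generated by $\m$ has finite dimension. Choose a monic $\pi_0$ with $\pi_0(0)\neq0$ such that all $\pi_0(X_a)$ vanish in it, and put $\pi=\pi_0^{|\beta|}$. In this quotient, any product of at most $|\beta|$ factors $X-X_a$ divides $\pi(X)$. Therefore $(\N^-\mathfrak I_i)_\beta\subset\m\N^-_\beta$.\qed

\subsection{Structure of prime ideals}

\begin{thm}\label{prime}
Every nonzero prime ideal of $\U_\mu$ has the form $\Ind_n(\q)$, where $\q$ is a prime ideal containing $\N^+_\beta$ and $\N^-_\beta$ for all $\beta$ of large height.
\end{thm}

\demo By proposition \ref{finite} we can write the ideal as $\Ind_n(\q)$ with $\q$ prime and $|n|$ maximal. We have $\q\neq0$ by lemma \ref{sep}. By proposition \ref{step}, no $x^\pm_{i,r}$ is regular in $A=\U_{\mu+\alpha_n^\vee}/\q$.

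Take $R$ as in lemma \ref{window}, and let $T$ be the intersection of the $x^\pm_{i,r}$-torsion ideals for $i\in I$ and $|r|\leq R$. As $A$ is prime, $T\neq0$. For $b\in T$, lemma \ref{window} gives $k$ with $\N^\pm_{k\alpha_j}b=0$ for all $j$.

For $i\neq j$, the Serre relation for $x_j^\pm[f]$ and $x^\pm_{i,r}$ gives $x_j^\pm[f]^{l+3}x^\pm_{i,r}\in\N^\pm x_j^\pm[f]^l$. Hence
$$\N^\pm_{(l+3)\alpha_j}\,x^\pm_{i,r}\subset\N^\pm\N^\pm_{l\alpha_j},$$
and this is obvious for $i=j$. So $\N^\pm_{(k+3|\gamma|)\alpha_j}$ kills $\N^\pm_\gamma b$. Applying this successively to the factors in lemma \ref{dem}, we find that $\N^\pm_\beta b=0$ for $|\beta|$ large.

In particular we can choose $b\neq0$ in $T$ killed by all the $x^+_{i,r}$. Then $Ab=\sum_{|\beta|\leq K}\Ha\N^-_\beta b$ for some $K$, and this left ideal is killed by $\N^\pm_\gamma$ for $|\gamma|>K$. A nonzero left ideal of a prime algebra is a faithful module, so $\N^\pm_\gamma\subset\q$ for $|\gamma|>K$.\qed

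\section{Primitive ideals}\label{prim}

\subsection{Iterated localization}
Let $i_1,\dots,i_N$ be a sequence containing each $i$ exactly $n_i$ times, and put $\nu=\mu+\alpha_n^\vee$. Composing the $\Phi_{i_a}$ gives an injective morphism
$$\Phi:\U_\mu\to\D\otimes\U_\nu,\qquad\D=\D_{i_1}\otimes\dots\otimes\D_{i_N},$$
with $\Ind_n(J)=\Phi^{-1}(\D\otimes J)$.

The group $G=(\ZZ/2\ZZ)^N$ acts on $\D\otimes\U_\nu$. Its $a$-th generator $g_a$ sends $s_a$ to $-s_a$, multiplies $y_b$ by $(-1)^{C_{i_a,i_b}}$ for $b>a$, fixes the other generators of $\D$, and acts by $\sigma_{i_a}$ on $\U_\nu$. By theorem \ref{loc}, $\Phi(\U_\mu)$ is fixed by $G$. Below, a monomial is a nonzero multiple of a product of the $s_a^{\pm1}$ and $y_a^{\pm1}$.

\begin{lem}\label{clear}
For each finite set $\mathcal F$ of $G$-invariant elements of $\D\otimes\U_\nu$, there is a monomial $m\in\Phi(\U_\mu)$ with $m\mathcal F\subset\Phi(\U_\mu)$.
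\end{lem}

\demo We use induction on $N$, and write $\Phi=(\mathrm{id}\otimes\Phi')\Phi_{i_1}$. Expand the elements of $\mathcal F$ in the monomials of $\D_{i_1}$. The coefficients are fixed by $g_2,\dots,g_N$, so some monomial $m'$ in the image of $\Phi'$ multiplies all of them into this image. Replacing $m'$ by its square, we may assume that $g_1$ fixes it. Then $m'$ and the elements of $m'\mathcal F$ are images under $\mathrm{id}\otimes\Phi'$ of elements fixed by $g$, since $\Phi'$ is injective and equivariant. By theorem \ref{loc} ii), $m=t^Km'$ is suitable for $K$ large.\qed

\subsection{Proof of theorem \ref{main}}

\subsubsection{Every nonzero primitive ideal is a $J(n,M)$}
Let $\p\neq0$ be primitive, and write $\p=\Ind_n(\q)$ as in theorem \ref{prime}. Put $A=\U_\mu/\p$ and $A'=\U_\nu/\q$, so that $A\subset\D\otimes A'$.

Let $a$ be a product of generators $x^-$, and $b$ a product of generators $x^+$, each nonzero in $A'$ and of maximal length. In $A'$ we have $a\Ha x^-_{i,r}=0$ and $x^+_{i,r}\Ha b=0$. By the triangular decomposition and the commutativity of $\Ha$,
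\begin{equation}\label{mart}
(ah)\,v\,b=a\,v\,(hb)\qquad(h\in\Ha,\ v\in A').
\end{equation}

Take for $h$ one of the $G$-invariant elements $h_{j,m}$, $k_j^{\pm2}$. The elements $a$ and $b$ are eigenvectors of $G$, and every character of $G$ is carried by a product of the variables $s_1,\dots,s_N$. So lemma \ref{clear} gives monomials $m,m'$ such that
$$a_1=m\,ah,\qquad a_2=m\,a,\qquad b_1=m'\,b,\qquad b_2=m'\,hb$$
all lie in $A$. By (\ref{mart}), $a_1vb_1=a_2vb_2$ for all $v\in A$.

We now use an argument of Martindale \cite{Ma}. In a faithful simple $A$-module, choose a vector $e$ with $b_1e\neq0$. If $b_1e$ and $b_2e$ were independent, the density theorem would give $v$ with $vb_1e=0$ and $a_2vb_2e\neq0$. So $b_2e=\lambda b_1e$ for a scalar $\lambda$. Then $(a_1-\lambda a_2)Ab_1e=0$, whence $a_1=\lambda a_2$. Thus $a_2A(b_2-\lambda b_1)=0$, and $b_2=\lambda b_1$.

So $hb\in\CC b$ for all these $h$. It follows that $\Ha b$ has finite dimension, and contains an eigenvector $e_0$ of $\Ha$. The left ideal $M=A'e_0$ is a faithful $A'$-module. It is a highest weight module, the direct sum of finitely many weight spaces $M_\beta=\N^-_\beta e_0$.

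The module $M$ is simple. Indeed a nonzero submodule contains a nonzero $e\in M_\beta$ killed by the $x^+_{i,r}$. As $A'$ is prime, $0\neq aA'e=a\Ha e\subset a\N^-_\beta e_0$, which forces $\beta=0$.

It remains to see that $M$ has finite dimension. By simplicity and the triangular decomposition, the vectors killed by all $x^-_{i,r}$ form a single weight space $M_\beta$, which is a simple $\Ha$-module. So $\dim M_\beta=1$, and $(\m\N^-_\beta)e_0=0$ for a maximal ideal $\m$ of $S_\beta$. Choose $\pi_0$ for $\m$ as in the proof of lemma \ref{dem}.

Let $F\in\N^-_\gamma$ be given, on some word, by a multiple of some $\pi_0(X_c)$. Then $\N^-_{\beta-\gamma}Fe_0=0$. Every nonzero vector of $M$ can be lowered to a nonzero vector of $M_\beta$, so $Fe_0=0$. Thus $M_\gamma$ is spanned by the products of generators $x^-_{i,r}$ with $0\leq r<\deg\pi_0$ applied to $e_0$. Hence $\dim M<\infty$, $\q=\Ann M$ and $\p=J(n,M)$.

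\subsubsection{End of the proof of i)}
The ideals $J(n,M)$ are primitive by corollary \ref{res} iv).

Fix $i$ and put $\Psi(z)=\phi_i^+(z)-\phi_i^-(z)=\sum_r\Psi_rz^r$. On a finite dimensional module, $\Psi(z)$ is killed by a polynomial with constant term $1$: this follows from (\ref{pm}), because $[h_{i,1},\cdot]$ shifts the modes of $x_i^+(z)$. By (\ref{Delta}), the image of $\Psi(z)$ modulo $J(n,M)$ is therefore killed by such a polynomial with coefficients in $\CC[w_1,\dots,w_N]$.

Fix $r>|\alpha_i(\mu)|$. It follows that $J(n,M)$ contains the Hankel determinants $\det(\Psi_{r+c+c'})_{1\leq c,c'\leq K}$ for all large $K$. They are nonzero elements of $\Ha$, defined over $\QQ(q)$. In particular $J(n,M)\neq0$.

Choose a character $\psi$ whose values on the $k_j$ and $h_{j,m}$ are algebraically independent over $\QQ(q)$. None of these determinants kills $L(\psi)$. So $\Ann L(\psi)$ is not a $J(n,M)$, and it must be zero.

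\subsubsection{Proof of ii)}
The condition is sufficient by corollary \ref{res} iii) and proposition \ref{comm}.

Conversely, suppose $\Ind_i(\q)=\Ind_i(\q')$ with $\q,\q'$ prime. Then $\q\cap\sigma_i\q=\q'\cap\sigma_i\q'$ by corollary \ref{res} iii), so $\q'$ equals $\q$ or $\sigma_i\q$. Using proposition \ref{comm}, we may thus cancel the common factors $\Ind_i$ in an equality $J(n,M)=J(n',M')$, at the cost of twisting $M'$ by the corresponding $\sigma_i$. So we may assume that $n$ and $n'$ have disjoint supports.

If $n_i>0$, then $x^+_{i,0}$ is not nilpotent modulo $J(n,M)$, since $\Phi_i(x^+_{i,0})=y$. As $n_i'=0$, formulas (\ref{Delta}) show that it is nilpotent modulo $J(n',M')$. This is impossible, so $n=0$, and likewise $n'=0$. Then $M$ and $M'$ have the same annihilator, so they are isomorphic.

\subsubsection{Proof of iii)}
Let $G_0\subset G$ be the subgroup acting trivially on $\U_\nu$. The twists of $M$ by the elements of $G/G_0$ have distinct highest weights. So each isotypic component of $\U_\nu$ under $G/G_0$ maps onto $\End(M)$. Hence the image of $(\D\otimes\U_\nu)^G$ in $\D\otimes\End(M)$ is
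$$\mathcal A=\D^{G_0}\otimes\End(M),$$
and $\D^{G_0}$ is a quantum torus of rank $2|n|$.

The algebra $A=\U_\mu/J(n,M)$ is contained in $\mathcal A$. By lemma \ref{clear}, any finite subset of $\mathcal A$ is multiplied into $A$ by a monomial of $A$. So $A$ is a left order in the ring of fractions of $\mathcal A$. Moreover $A$ contains $2|n|$ monomials with independent exponents, so its Gelfand-Kirillov dimension is at least $2|n|$. It is at most that of $\mathcal A$, which is $2|n|$.\qed

\subsection{Example}
Take $\Glie=sl_2$ and $\mu=0$. Here $\sigma_1$ is trivial. So the nonzero primitive ideals of $\U_q(Lsl_2)$ are in bijection with the rational functions
$$\psi(z)=R(z)\frac{P(zq^{-1})}{P(zq)},\qquad\deg R=2n,\qquad\psi(0)\cdot\lim_{z\to\infty}z^{-2n}\psi(z)=1,$$
where $n\in\NN$, and $P,R$ are polynomials which are nonzero at $0$. The case $n=0$ gives the annihilators of the finite dimensional simple modules.

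Let $n=1$ and $\psi(z)=c(1-a_1z)(1-a_2z)$, with $c^2a_1a_2=1$. Then $M$ has dimension $1$, and $J(1,M)$ is the kernel of
$$k\mapsto cs^2,\qquad x_r^+\mapsto w^ry,\qquad x_r^-\mapsto\kappa\,y^{-1}s^2w^r\psi(w^{-1}).$$
Since $w$ is a multiple of the image of $k$, the image is generated by $k^{\pm1}$ and $x_0^\pm$. It is a central quotient of $\U_q(sl_2)$, and we recover the minimal primitive ideals of $\U_q(sl_2)$ pulled back by the evaluation morphisms.

Now take instead
$$\psi(z)=c(1-a_1z)(1-a_2z)\frac{1-q^{2-2d}az}{1-az},$$
with $d\geq2$, $a_1,a_2\notin aq^{2\ZZ}$ and $c^2a_1a_2=q^{2d-2}$. Then $\dim M=d$, and the primitive quotient has Gelfand-Kirillov dimension $2$ and Goldie rank $d$. It does not come from an evaluation morphism, because the infinite dimensional primitive quotients of $\U_q(sl_2)$ are domains.

\begin{thebibliography}{GKLO}

\bibitem[BS]{BS} R. Biswal and S. Sierra, \emph{Ideals in enveloping algebras of affine Kac-Moody algebras}, Algebra Number Theory 19 (2025).

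\bibitem[Br]{Br} J. Brundan, \emph{M\oe glin's theorem and Goldie rank polynomials in Cartan type A}, Compos. Math. 147 (2011).

\bibitem[Ca]{Ca} G. Cauchon, \emph{Effacement des d\'erivations et spectres premiers des alg\`ebres quantiques}, J. Algebra 260 (2003).

\bibitem[Ch]{Ch} V. Chari, \emph{Annihilators of Verma modules for Kac-Moody Lie algebras}, Invent. Math. 81 (1985).

\bibitem[CP1]{CP} V. Chari and A. Pressley, \emph{A Guide to Quantum Groups}, Cambridge University Press, 1994.

\bibitem[CP2]{CP2} V. Chari and A. Pressley, \emph{Weyl modules for classical and quantum affine algebras}, Represent. Theory 5 (2001).

\bibitem[Du]{Du} M. Duflo, \emph{Sur la classification des id\'eaux primitifs dans l'alg\`ebre enveloppante d'une alg\`ebre de Lie semi-simple}, Ann. of Math. 105 (1977).

\bibitem[FT]{FT} M. Finkelberg and A. Tsymbaliuk, \emph{Multiplicative slices, relativistic Toda and shifted quantum affine algebras}, Progr. Math. 330 (2019).

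\bibitem[GKLO]{GKLO} A. Gerasimov, S. Kharchev, D. Lebedev and S. Oblezin, \emph{On a class of representations of the Yangian and moduli space of monopoles}, Comm. Math. Phys. 260 (2005).

\bibitem[Gr]{Gr} P. Gross\'e, \emph{On quantum shuffle and quantum affine algebras}, J. Algebra 318 (2007).

\bibitem[GTW]{GTLW} S. Gautam, V. Toledano Laredo and C. Wendlandt, \emph{The meromorphic $R$-matrix of the Yangian}, Progr. Math. 340 (2021).

\bibitem[H1]{H1} D. Hernandez, \emph{Representations of quantum affinizations and fusion product}, Transform. Groups 10 (2005); arXiv:math/0312336.

\bibitem[H2]{H2} D. Hernandez, \emph{Representations of shifted quantum affine algebras}, Int. Math. Res. Not. (2023).

\bibitem[Jo]{Jo} A. Joseph, \emph{Quantum Groups and Their Primitive Ideals}, Springer, 1995.

\bibitem[KPW]{KPW} J. Kamnitzer, K. Pham and A. Weekes, \emph{Hamiltonian reduction for affine Grassmannian slices and truncated shifted Yangians}, Adv. Math. 399 (2022).

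\bibitem[Lo]{Lo} I. Losev, \emph{Finite-dimensional representations of $W$-algebras}, Duke Math. J. 159 (2011).

\bibitem[Ma]{Ma} W. S. Martindale, \emph{Prime rings satisfying a generalized polynomial identity}, J. Algebra 12 (1969).

\bibitem[Ne]{Ne} A. Negu\c{t}, \emph{Category $\mathcal{O}$ for quantum loop algebras, revisited}, preprint (2025).

\bibitem[NT]{NT} A. Negu\c{t} and A. Tsymbaliuk, \emph{Quantum loop groups and shuffle algebras via Lyndon words}, Adv. Math. 439 (2024).

\bibitem[Pr]{Pr} A. Premet, \emph{Enveloping algebras of Slodowy slices and Goldie rank}, Transform. Groups 16 (2011).

\bibitem[Re]{Re} M. Reineke, \emph{Feigin's map and monomial bases for quantized enveloping algebras}, Math. Z. 237 (2001).

\bibitem[VV]{VV} M. Varagnolo and E. Vasserot, \emph{Representations of shifted affine quantum groups and Coulomb branches}, arXiv:2503.06262.

\end{thebibliography}

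\end{document}
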